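\documentclass[reqno,a4paper,oneside]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{algorithm,algpseudocode}
\usepackage[textheight=640pt]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Jac}{Jac}

\title[The Complexity of Arnold's Classification]
{The Complexity of Arnold's Classification of Complex Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

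\begin{document}

\begin{abstract}
Arnold's classification divides isolated hypersurface singularities into types, the $\mu$-constant strata, arranges the types in series, and provides a classifier which finds the type of a given germ. B\"ohm, Marais and Pfister have extended the classifier to an unbounded class of singularities of corank two. We determine the complexity of the general problem. Deciding whether two germs have the same type is PSPACE-complete in every fixed number $n\geq 3$ of variables. For cubic polynomials in arbitrarily many variables it is EXPSPACE-complete, already in corank three, so that an efficient general classifier is unconditionally impossible. Both statements persist for pairs of topologically equivalent germs. It is undecidable whether two series of corank three have a type in common, and it is NP-hard to compute the modality in three variables. To obtain these results, we simulate Turing machines by $\mu$-constant deformations of surface singularities.
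\end{abstract}

\maketitle

\section{Introduction}

The classes in Arnold's lists of isolated hypersurface singularities \cite{A1976,AGV} are $\mu$-constant strata. Two germs belong to the same class, or have the same \emph{type}, if they can be joined by a path of germs with constant Milnor number. Most of the listed types come in series, such as $x^2y+y^{k-1}$ or $xyz+x^p+y^q+z^r$, in which some exponents depend linearly on integer parameters. The lists are accompanied by a determinator, a procedure which locates a given germ in them.

The determinator has been developed further by B\"ohm, Marais and Pfister. After treating corank and modality $\leq 2$ in \cite{BMP1}, they give in \cite{BMP2} algorithms for the type, the modality and a normal form of any germ of corank $\leq 2$ which is equivalent to one with non-degenerate Newton boundary. The values of the moduli are found in \cite{BMP3}. For an arbitrary plane curve singularity, the type is determined by the characteristic exponents and the intersection numbers of the branches \cite{GLS}. These are read off from Puiseux expansions, which can be computed in polynomial time \cite{Walsh}.

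In three variables, $\mu$-constant strata are less well behaved. They can be singular \cite{Luengo}, and germs with the same link and the same monodromy zeta function can have different types \cite{Oka}, see also \cite{EO}. Such examples leave open whether some other invariant would give an efficient classifier. As far as we know, no lower bound for this problem has been published.

We prove the following results.
\begin{enumerate}
\item For every fixed $n\geq 3$, deciding whether two polynomials in $n$ variables define singularities of the same type is PSPACE-complete (Theorem~\ref{thm:complexity}).
\item If $n$ is not fixed, the problem is EXPSPACE-complete, already for cubic polynomials of corank three (Theorem~\ref{thm:complexity}). This gives an exponential lower bound for every classifier, which does not depend on any conjecture (Corollary~\ref{cor:classifier}).
\item No algorithm decides whether two given series of singularities of corank three have a type in common (Theorem~\ref{thm:series}).
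\item Computing the modality of a germ in three variables is NP-hard (Theorem~\ref{thm:modality}).
\end{enumerate}
The lower bounds in (1) and (2) hold for rational coefficients. They also hold for pairs consisting of a germ and its complex conjugate. Such germs are topologically equivalent, so the difficulty remains when the topological type is known. By (2), recognizing types has the same complexity as the ideal membership problem, whose hardness is due to Mayr and Meyer \cite{MM}.

The first three results come from one construction. To a Turing machine we associate two series of surface singularities whose tangent cones consist of a conic and three pencils of lines. The two series share a type if and only if the machine halts (Theorem~\ref{thm:machine}).

Several earlier ideas enter the proof. The passage from projective plane curves to superisolated singularities is due to Luengo \cite{Luengo}, and Eyral and Oka \cite{EO,Oka} have used it to separate strata. The encoding of equations by incidences goes back to von Staudt and Mn\"ev \cite{Mnev}. Scheiblechner \cite{Sch} has shown that connectedness of arbitrary complex varieties is PSPACE-hard. Reversible rewriting as a model of computation is due to Post \cite{Post}, and Wrochna \cite{Wrochna} has turned it into a reconfiguration problem on paths and cycles. The trick of adding pairs of variables to simplify a germ is used by Stevens \cite{Stevens}.

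Two requirements prevent a direct use of the universality theorems. We need control of connected components, which may fall apart when configurations with accidental incidences are removed. We also need tangent cones which consist of arbitrarily many lines and still have a short equation. We meet both requirements by indexing the cells of the tape by roots of unity, with the conic carrying the content of the cell $\theta$ to the cell $\theta^2$.

The sections are arranged in the following way. Section~\ref{sec:prelim} fixes the definitions and states the results which we quote. In Section~\ref{sec:cone} we show that the type of a superisolated singularity is governed by the equisingular deformations of its tangent cone, and we describe these for our curves. In Section~\ref{sec:encoding} we encode cyclic systems of equations in such curves (see Algorithm~\ref{alg:labels} and Theorem~\ref{thm:encoding}). Section~\ref{sec:machine} contains the simulation of Turing machines. We deduce (1)--(3) in Section~\ref{sec:complexity}, and (4) in Section~\ref{sec:modality}.

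\section{Definitions and Preliminary Results}\label{sec:prelim}

We write $\OO_n=\C\{x_1,\ldots,x_n\}$, with maximal ideal $\m$. For $f\in\m^2$, the ideal generated by the partial derivatives is $\Jac(f)$, and the Milnor number is $\mu(f)=\dim\OO_n/\Jac(f)$. If $\mu=\mu(f)$ is finite, then $f$ is right-equivalent to every germ with the same $(\mu+1)$-jet. By the Splitting Lemma, $f$ is right-equivalent to the sum of a germ in $\m^3\subset\OO_k$ and a non-degenerate quadratic form in the other $n-k$ variables. The number $k$ is the corank. The first summand, which is unique up to right-equivalence, is the residual part. See \cite{AGV,GLS} for these facts.

\begin{defn}
Let $f\in\m^2$ have finite Milnor number $\mu$, and consider the set of all polynomials in $\m^2$ of degree $\leq\mu+1$ with Milnor number $\mu$. The \textbf{$\mu$-constant stratum} of $f$ is the connected component of this set in which the $(\mu+1)$-jet of $f$ lies. Two germs have the same \textbf{type} if their $\mu$-constant strata coincide.
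\end{defn}

The strata are constructible, hence path connected. Right-equivalent germs have the same type, since the group of jets of coordinate changes is connected.

\begin{theorem}[{\cite[Theorem 1.1]{FP}}]\label{thm:FP}
In a continuous family of power series $f_t$, $t\in[0,1]$, with constant finite Milnor number, the multiplicity is constant.
\end{theorem}

\begin{lemma}\label{lem:stable}
Two germs in $\m^2\subset\OO_n$ with finite Milnor number have the same type if and only if they have the same corank and their residual parts have the same type.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. Conversely, let $F_t$ be a path in a stratum, and let $F_{t_0}$ have corank $k$. Choose linear coordinates $(x,y)\in\C^k\times\C^{n-k}$ such that the $2$-jet of $F_{t_0}$ is a non-degenerate form in $y$. For $t$ near $t_0$, solve $\partial F_t/\partial y=0$ as $y=\eta_t(x)$, and put $f_t(x)=F_t(x,\eta_t(x))$. Then $F_t$ is right-equivalent to $f_t+\sum y_j^2$. The family $f_t$ is continuous with constant Milnor number, and $f_{t_0}\in\m^3$. By Theorem~\ref{thm:FP} we have $f_t\in\m^3$, so $f_t$ is the residual part of $F_t$. Hence the corank and the type of the residual part are locally constant in $t$.
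\end{proof}

\begin{notation}
Let $0\neq c\in\C[x,y,z]$ be a form of degree $d\geq3$, with zero set $V(c)\subset\PP^2$. We write $\pi(c)$ for the degree of the polar map $\nabla c\colon\PP^2\dashrightarrow\PP^2$, which is zero if the map is not dominant. If $c$ is reduced, $\nu(c)$ denotes the sum of the Milnor numbers of the singular points of $V(c)$. In this case $\Sigma(c)$ is the connected component containing $c$ of the set of reduced forms $c'$ of degree $d$ with $\nu(c')=\nu(c)$.
\end{notation}

\begin{defn}
A germ $f=c+f_{d+1}+\ldots\in\OO_3$, written as a sum of forms of degrees $d,d+1,\ldots$ with $d\geq3$, is \textbf{superisolated} if $c$ is reduced and $f_{d+1}$ vanishes at no singular point of $V(c)$.
\end{defn}

We will use the following known facts.

\begin{theorem}\label{thm:facts}
Let $f\in\OO_3$ have finite Milnor number and initial form $c$ of degree $d\geq 3$.
\begin{enumerate}
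\item If $c$ is reduced, then $\pi(c)=(d-1)^2-\nu(c)$ and $\chi(\PP^2\setminus V(c))=d^2-3d+3-\nu(c)$, see \cite{DP}.
\item The Lefschetz number of the $d$-th power of the monodromy of $f$ is $d\cdot\chi(\PP^2\setminus V(c))$, see \cite{AC,DL}.
\item The characteristic polynomial of the monodromy depends only on the type of $f$, see \cite{Var}.
\end{enumerate}
Moreover, every superisolated germ with initial form $c$ has Milnor number $(d-1)^3+\nu(c)$, see \cite{Luengo,Artal}.
\end{theorem}

\begin{defn}
The \textbf{type problem} asks whether two given polynomials in $\m^2$, with finite Milnor numbers and coefficients in $\Q(\sqrt{-1})$, have the same type. If the number of variables is fixed, a polynomial is given by the list of all its coefficients up to its degree. Otherwise it is given by the list of its non-zero terms. Numbers are written in binary.
\end{defn}

Recall that PSPACE and EXPSPACE consist of the problems which can be decided, on inputs of length $s$, in space $s^{O(1)}$ and $2^{s^{O(1)}}$, respectively. Completeness refers to many-one reductions in polynomial time.

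\begin{theorem}[\cite{Canny1,Canny2}]\label{thm:canny}
Given polynomial equations with rational coefficients and two rational solutions, one can decide in polynomial space whether these lie in the same connected component of the set of real solutions.
\end{theorem}

\section{Tangent Cones along a $\mu$-Constant Stratum}\label{sec:cone}

In this section we pass from germs to plane curves, and from plane curves to finite sets of numbers. For the first step we have to exclude that the tangent cone acquires a multiple component along the stratum. Oka \cite{Oka} does this for particular examples. We use the following estimate.

\begin{lemma}\label{lem:estimate}
Let $f\in\OO_3$ have finite Milnor number and initial form $c$ of degree $d\geq3$. If $r$ is the degree of the reduced curve $V(c)$, then
\[
\mu(f)\geq d^3-d^2-d(r-1)-\pi(c).
\]
Equality holds if $f$ is superisolated.
\end{lemma}

\begin{proof}
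The ideal $I=\Jac(c)+\m^d$ contains $\Jac(f)$, so the Samuel multiplicities satisfy $\mu(f)=e(\Jac(f))\geq e(I)$. Three general linear combinations of generators of $I$ generate a reduction of $I$. Hence $e(I)$ is the multiplicity of the origin as a solution of
\[
\nabla c+b=0,
\]
where $b=(b_1,b_2,b_3)$ is a triple of general forms of degree $d$. The $b_i$ have no common zero in $\PP^2$, so this system has $d^3$ solutions in $\C^3$, counted with multiplicity. The non-zero solutions are simple by Bertini's theorem.

The degrees of $\nabla c$ and $b$ differ by one. Therefore the non-zero solutions correspond bijectively to the points of $\PP^2$ at which $\nabla c$ is non-zero and proportional to $b$. These give isolated intersection points of the graph of $b\colon\PP^2\to\PP^2$ with the closure of the graph of $\nabla c$. Since $\PP^2\times\PP^2$ is homogeneous, their number is at most the intersection number of the two surfaces \cite[\S12.2]{Fulton}. The greatest common divisor of the partial derivatives of $c$ has degree $d-r$. So the two surfaces have multidegrees $(1,d,d^2)$ and $(1,r-1,\pi(c))$, and their intersection number is $d^2+d(r-1)+\pi(c)$. This proves the inequality.

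For reduced $c$, the right hand side equals $(d-1)^3+\nu(c)$ by Theorem~\ref{thm:facts}, which gives the last claim.
\end{proof}

\begin{prop}\label{prop:cone}
Let $f$ be superisolated with initial form $c$. Every germ of the same type as $f$ has its initial form in $\Sigma(c)$. Conversely, every superisolated germ with initial form in $\Sigma(c)$ has the same type as $f$.
\end{prop}

\begin{proof}
Let $f_t$, $t\in[0,1]$, be a path in the stratum starting at the jet of $f$. By Theorem~\ref{thm:FP}, the initial forms $c_t$ have constant degree $d$, so they vary continuously. The set $U$ of all $t$ with $c_t$ reduced is open and contains $0$. By Theorem~\ref{thm:facts}(2) and (3), the number $\chi(\PP^2\setminus V(c_t))$ is constant. Hence $\nu(c_t)=\nu(c)$ and $\pi(c_t)=\pi(c)$ for $t\in U$.

Now let $t$ lie in the closure of $U$. A general fibre of $\nabla c_t$ consists of $\pi(c_t)$ points at which the map is locally biholomorphic. Such points persist under small changes of $c_t$, so $\pi(c_t)\leq\pi(c)$. Writing $r$ for the degree of the reduced curve $V(c_t)$, Lemma~\ref{lem:estimate} gives
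\[
d^3-d^2-d(d-1)-\pi(c)=\mu(f)=\mu(f_t)\geq d^3-d^2-d(r-1)-\pi(c).
\]
Thus $r=d$. So $U=[0,1]$, and $c_t$ is a path in $\Sigma(c)$.

For the converse, consider the superisolated jets with initial form in $\Sigma(c)$. They all have Milnor number $\mu(f)$. They form an open subset of the product of $\Sigma(c)$ with the space of terms of higher degree, and the fibres of this subset over $\Sigma(c)$ are non-empty and Zariski open. Hence the subset is connected.
\end{proof}

The next lemma is standard, and we recall the argument.

\begin{lemma}\label{lem:isotopy}
For $c'\in\Sigma(c)$ there are a path $c_t$ in $\Sigma(c)$ from $c$ to $c'$ and an isotopy $h_t$ of $\PP^2$, with $h_0$ the identity, which maps each irreducible component of $V(c)$ onto an irreducible component of $V(c_t)$ of the same degree.
\end{lemma}

\begin{proof}
The set $\Sigma(c)$ is constructible, so $c$ and $c'$ are joined by a chain of holomorphic discs. Consider one such family, and a singular point $p$ of one of its members. Since $\nu$ is constant, all critical points near $p$ of a local equation of a nearby member lie on that member. By the non-splitting theorem \cite{Le}, there is only one such critical point. So the singular points form disjoint holomorphic sections with constant Milnor numbers. For plane curves this implies the Whitney conditions along the sections \cite{Teissier}. Thom's isotopy lemma now gives an isotopy which preserves the curves and their singular points. It therefore preserves the irreducible components, and also their homology classes.
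\end{proof}

We now introduce the curves which will be used.

\begin{notation}
For a finite set $S\subset\C$ with $0\in S$ and $|S|\geq3$, put
\[
c_S=z\,(yz-x^2)\prod_{s\in S}(x-sz)(y-sz)(x+y-sz).
\]
We consider relations of the following kinds between elements $a,b,c$ of $S$, which need not be distinct:
\[
\begin{array}{lll}
\text{(R0)}\ \ a=b, & \text{(R1)}\ \ a+b=c, & \text{(R2)}\ \ a^2=b,\\[1mm]
\text{(R3)}\ \ a+a^2=b,\qquad & \text{(R4)}\ \ a=(b-a)^2,\qquad & \text{(R5)}\ \ 4a=-1.
\end{array}
\]
\end{notation}

\begin{prop}\label{prop:sets}
Let $S$ and $S'$ be sets as above.
\begin{enumerate}
\item If a bijection $S\to S'$ and its inverse preserve all relations {\rm (R1)--(R5)}, then $\nu(c_S)=\nu(c_{S'})$.
\item If $-1/4\notin S$ and a projective transformation $g$ maps $V(c_S)$ onto $V(c_{S'})$, then $g$ is the identity and $S=S'$.
\item For $c'\in\Sigma(c_S)$ there is a continuous family of injections $\psi_t\colon S\to\C$, $t\in[0,1]$, starting at the inclusion and preserving the relations {\rm (R1)} and {\rm (R2)}, such that $V(c')$ is projectively equivalent to $V(c_{\psi_1(S)})$.
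\end{enumerate}
\end{prop}

\begin{proof}
(1) If $r_p$ components pass through a singular point $p$, its Milnor number is $2\delta_p-r_p+1$. All components are smooth, so $\sum\delta_p$ depends only on $|S|$, by B\'ezout's theorem. The numbers $r_p$ are determined by the concurrences of the lines, by the intersection points of lines which lie on the conic, and by the tangent lines. At infinity these data depend only on $|S|$. In the chart $z=1$, concurrence of three lines is expressed by (R1). The intersection point of two lines lies on $y=x^2$ if and only if (R2), (R3) or (R4) holds, according to the pencils of the two lines. The only lines of the three pencils which are tangent to the conic are $z=0$, $y=0$ and $x+y=-z/4$.

(2) The map $g$ preserves the conic, and hence the pair of tangent lines $y=0$ and $z=0$. The line $z=0$ contains exactly three singular points of either curve, while $y=0$ contains at least four. So $g$ preserves both lines. It then preserves their points of tangency $(0:0:1)$ and $(0:1:0)$, the line $x=0$ joining them, and the remaining line $x+y=0$ through $(0:0:1)$. A diagonal transformation which preserves this last line and the conic is the identity.

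(3) Apply Lemma~\ref{lem:isotopy}. The lines and the conic move continuously, and all incidences and tangencies are preserved. Choose coordinates, continuously in $t$, such that the images of the lines $x=0$, $y=0$, $z=0$ keep their equations. The images of the line $x+y=0$ and of the conic then have equations $x+\kappa y=0$ and $yz=\kappa'x^2$ with $\kappa\kappa'\neq0$. Rescaling $y$ and $z$, we achieve $\kappa=\kappa'=1$. The lines belonging to $s\in S$ now have equations
\[
x=\psi^1_t(s)z,\qquad y=\psi_t^2(s)z,\qquad x+y=\psi_t^3(s)z,
\]
where the maps $\psi_t^j$ are injective and vanish at $0$. A relation $a+b=c$ gives $\psi^1_t(a)+\psi^2_t(b)=\psi^3_t(c)$. Taking $a=0$ or $b=0$, we see that the three maps are equal to one map $\psi_t$. It preserves (R1), and by the incidences with the conic also (R2).
\end{proof}

\section{Encoding Cyclic Systems of Equations in Surface Singularities}\label{sec:encoding}

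In this section we associate germs to solutions of a system of equations, and compare the types of the germs with the connected components of the solution set.

\begin{notation}
For an odd integer $M\geq1$, let
\[
J_M=\{\theta\in\C\mid\theta^{2M}+\theta^M+1=0\}.
\]
This set consists of $2M$ roots of unity of odd order, all different from $1$. Squaring permutes $J_M$ without fixed points, and we write $\theta\mapsto\theta^-$ for the inverse permutation. If $M$ is a power of $3$, then squaring is a single cycle, since $2$ is a primitive root modulo $3M$.
\end{notation}

\begin{defn}
A \textbf{cyclic system} in $N$ variables consists of finitely many pairs $(Q_e,L_e)$ of polynomials in $\Z[v_1,\ldots,v_N]$ with $\deg Q_e\leq2$ and $\deg L_e\leq1$, and of a finite set $P\subset\Z[\sqrt{-1}]^N$. Its \textbf{size} is the length of these data with all integers written in unary. Its solution sets are
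\[
V_M=\{v\colon J_M\to\C^N\mid Q_e(v(\theta))=L_e(v(\theta^2))\text{ for all $e$ and all $\theta\in J_M$}\}.
\]
A point $v\in V_M$ is \textbf{marked} if all its values lie in $P$. A pair $(a,b)\in P^2$ is \textbf{admissible} if $Q_e(a)=L_e(b)$ for all $e$.
\end{defn}

We will construct a finite set $\Lambda$ of labels, a list of \emph{prescribed} relations $\lambda+\kappa=\rho$ between labels, and values $s_\lambda(a,b)$ for all $\lambda\in\Lambda$ and all admissible pairs $(a,b)$. The order of the two summands in a relation is ignored. None of these data depends on $M$.

\subsection*{Base labels}
Let $\mathcal L$ be the set of the linear forms $p_i$ and $p_i+p_j$, $i<j$, in variables $p_0,\ldots,p_N$. Their squares are a basis of the space of quadratic forms. For each $\ell\in\mathcal L$ we take two \emph{base labels} $[\ell]$ and $[\ell^2]$, and we prescribe
\[
[p_i]+[p_j]=[p_i+p_j].
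\]
Let $k=(k_0,\ldots,k_N)$ be a vector of positive integers, to be chosen below. For $a\in\C^N$ write $k+a=(k_0,k_1+a_1,\ldots,k_N+a_N)$. The values of the base labels are
\[
s_{[\ell]}(a,b)=\ell(k+b),\qquad s_{[\ell^2]}(a,b)=\ell(k+a)^2 .
\]

\subsection*{Linear equations}
Take a second set of variables $p'_0,\ldots,p'_N$, put $r=p_0/k_0$ and $r'=p_0'/k_0$, and consider the equations
\begin{equation}\label{eq:homog}
r^2=r',\qquad
r^2\,Q_e\Big(\frac{p_1}{r}-k_1,\ldots,\frac{p_N}{r}-k_N\Big)
=r'\,L_e\Big(\frac{p'_1}{r'}-k_1,\ldots,\frac{p'_N}{r'}-k_N\Big).
\end{equation}
The left hand sides are quadratic forms in $p$, and the right hand sides are linear forms in $p'$. After multiplication by $2k_0^2$, each equation is a linear equation with integer coefficients in the expressions $\ell(p)^2$ and $\ell(p')$. We replace these by the labels $[\ell^2]$ and $[\ell]$, and discard trivial equations. Repeating terms as necessary, each equation takes the form
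\begin{equation}\label{eq:long}
\varepsilon_1\beta_1+\ldots+\varepsilon_q\beta_q=0
\end{equation}
with signs $\varepsilon_j=\pm1$ and base labels $\beta_j$.

\subsection*{Auxiliary labels}
We break each equation \eqref{eq:long} into relations with three terms. Its partial sums may satisfy unwanted relations, so we insert additional summands which cancel in the end. For each equation take new labels $t_1,\ldots,t_{2q}$, called \emph{masks}, and new labels $u_j$, $j\in\Z/5q\Z$. Let $\xi_1,\ldots,\xi_{5q}$ be the sequence
\begin{equation}\label{eq:steps}
t_1,\,t_2,\,\varepsilon_1\beta_1,\ \ t_3,\,t_4,\,\varepsilon_2\beta_2,\ \ \ldots,\ \ t_{2q-1},\,t_{2q},\,\varepsilon_q\beta_q,\ \ -t_1,\,-t_2,\ldots,-t_{2q}.
\end{equation}
We prescribe $u_{j-1}+\xi_j=u_j$ for $j=1,\ldots,5q$, moving $\xi_j$ to the other side if its sign is negative. The masks and the labels $u_0$ form the set $F$ of \emph{free labels}.

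Given values of the base labels, these relations can be solved if and only if the equations \eqref{eq:long} hold. The values of the free labels are then arbitrary and determine all others. For an admissible pair $(a,b)$, the equations \eqref{eq:homog} hold with $p=k+a$ and $p'=k+b$. We give each free label an integer value which does not depend on the pair. This defines $s_\lambda(a,b)$ for all $\lambda\in\Lambda$, as a polynomial in $(a,b)$ with integer coefficients.

It remains to choose $k$ and the values of the free labels. Let
\[
\Omega=\{s\in\Z[\sqrt{-1}]\mid s\neq0,\ |\arg s|<\pi/12\}.
\]

\begin{lemma}\label{lem:choice}
The choices can be made, in time polynomial in the size of the system, such that for all admissible pairs $(a,b)$ the following holds.
\begin{enumerate}
\item The values $s_\lambda(a,b)$, $\lambda\in\Lambda$, are distinct and lie in $\Omega$.
\item They satisfy no relation {\rm (R1)} except the prescribed ones.
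\item If $(b,c)$ is admissible and $s_\lambda(a,b)^2=s_\kappa(b,c)$, then $\lambda=[\ell]$ and $\kappa=[\ell^2]$ for some $\ell\in\mathcal L$.
\item If $c\in P$ and $k_i+c_i=s_\lambda(a,b)$ for some $i\geq1$ and some $\lambda$, then $b_i=c_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We call an equality \emph{forbidden} if it would violate one of these conditions. Suppose we have $R$ non-zero polynomials of degree $\leq4$. Among any $4R+1$ integers there is one whose substitution for a given variable keeps all of them non-zero. We can therefore avoid forbidden equalities by choosing one variable at a time, provided none of them holds identically.

We first consider the base labels, with $k$ indeterminate. The leading forms of their values are $\ell(k)$ and $\ell(k)^2$, which are all distinct. Suppose that $s_\lambda+s_\kappa=s_\rho$ holds identically and involves a label $[\ell^2]$. The squares $\ell^2$ are linearly independent, so $\rho$ equals one of $\lambda,\kappa$, and the value of the other vanishes, which is false. Among the forms in $\mathcal L$, the only relations (R1) are the prescribed ones. Comparing leading forms also shows that no equality forbidden by (3) holds identically. An identity as in (4) forces $\lambda=[p_i]$ and $b_i=c_i$.

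So we find integers $k_i$ of polynomially bounded absolute value which avoid all forbidden equalities between base labels. We take $k_i\geq 10|a_i|$ for all $a\in P$. Then $|\arg\ell(k+a)|<\pi/24$, and the base values lie in $\Omega$. The lengths $q$ in \eqref{eq:long}, and hence $|\Lambda|$, are polynomially bounded.

Now fix $k$, and regard the values of the free labels as indeterminates. We denote labels and their values by the same letters. We claim that if $u_j$ and $u_{j'}$ belong to the same equation and $j-j'\not\equiv0,\pm1$, then $u_j-u_{j'}$ is not zero and is not, up to sign, a mask or a base value.

Indeed, the total sum of \eqref{eq:steps} is zero. So up to sign, the difference is the sum over either of two complementary cyclic intervals of \eqref{eq:steps}, both of length at least two. One of them contains at most $2q$ of the $4q$ entries $\pm t_i$. These entries are cyclically consecutive in $t_1,\ldots,t_{2q},-t_1,\ldots,-t_{2q}$, so none of them cancel. If there are at least two, the claim follows. Otherwise, since any two base entries are separated by two masks, the interval consists of one mask and one base entry. Its sum is then $\pm t_i$ plus a non-zero constant, and the claim follows again.

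In particular, all values are distinct. Consider an identity $\lambda+\kappa=\rho$ involving a label $u_j$. Comparing the coefficients of the indeterminates $u_0$, we see that it has the form $u_{j'}+\kappa=u_j$, where $u_j$ and $u_{j'}$ belong to the same equation and $\kappa$ is a mask or a base label. By the claim, $j-j'\equiv\pm1$. Masks and base values are distinct, and no two of them add up to zero, so the identity is prescribed. An identity which involves a mask but no $u_j$ would force a base value to vanish. Identities between base values have been treated above.

Finally, the value of a base label is now constant, and every other value has degree one in the indeterminates. So an identity as in (3) or (4) involves only base labels.

We now choose positive integers for the masks. Then we choose integers for the labels $u_0$, so large that all $u_j$ lie in $\Omega$. In both steps we avoid the forbidden equalities as explained above.
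\end{proof}

The construction is summarized in Algorithm~\ref{alg:labels}.

\begin{algorithm}[ht]
\caption{Labels and values for a cyclic system}\label{alg:labels}
\begin{algorithmic}[1]
\Require A cyclic system.
\Ensure Labels $\Lambda$, prescribed relations, and values $s_\lambda(a,b)$ as in Lemma~\ref{lem:choice}.
\State Create the base labels and their relations.
\State Choose $k_0,\ldots,k_N$ successively, avoiding the forbidden equalities between base values.
\State Write the equations \eqref{eq:homog} in the form \eqref{eq:long}.
\State For each of them, create the labels $t_i$, $u_j$ and the relations given by \eqref{eq:steps}.
\State Choose the values of the masks, and then of the labels $u_0$, avoiding the remaining forbidden equalities.
\State \Return $\Lambda$, the relations, and the values for all admissible pairs.
\end{algorithmic}
\end{algorithm}

Next we place one copy of $\Lambda$ over every element of $J_M$. Let $\widetilde W_M$ be the variety of all maps $\varphi\colon\Lambda\times J_M\to\C$ such that each $\varphi(\cdot,\theta)$ satisfies the prescribed relations, and
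\begin{equation}\label{eq:square}
\varphi([\ell],\theta)^2=\varphi([\ell^2],\theta^2)\qquad\text{for all }\ell\in\mathcal L,\ \theta\in J_M.
\end{equation}
Let $W_M\subset\widetilde W_M$ be the subset on which $\varphi([p_0],\theta)=k_0\theta$ for all $\theta$.

\begin{lemma}\label{lem:W}
The set $W_M$ is open and closed in $\widetilde W_M$. There is an isomorphism $W_M\cong V_M\times\C^{F\times J_M}$ whose first component $\varphi\mapsto v$ is given by $\varphi([p_i],\theta)=\theta\,(k_i+v_i(\theta))$.
\end{lemma}

\begin{proof}
For $\varphi\in\widetilde W_M$ put $p_i(\theta)=\varphi([p_i],\theta)$. The base labels over $\theta^2$ have the values $\ell(p(\theta^2))$ and $\ell(p(\theta))^2$. Thus a point of $\widetilde W_M$ is given by arbitrary values of the free labels, together with vectors $p(\theta)$ such that each pair $(p(\theta),p(\theta^2))$ satisfies \eqref{eq:homog}. The first of these equations says that $r(\theta)=p_0(\theta)/k_0$ satisfies $r(\theta^2)=r(\theta)^2$. Since squaring permutes $J_M$, there are only finitely many such functions $r$, which proves the first claim. For $r(\theta)=\theta$, the other equations are those of $V_M$, multiplied by $\theta^2$.
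\end{proof}

Consider the family of functions on $W_M$ which consists of the constant $0$ and the coordinates $\varphi(\lambda,\theta)$. We write $S_\varphi$ for the set of their values at $\varphi$. We call $\varphi$ \textbf{faithful} if every relation (R0)--(R5) between these functions which holds at $\varphi$ holds on all of $W_M$. The faithful points form a Zariski open subset $W_M^\circ$. A marked point $v\in V_M$ defines a point $\varphi_v\in W_M$ over $v$ by
\[
\varphi_v(\lambda,\theta)=\theta\cdot s_\lambda\big(v(\theta^-),v(\theta)\big).
\]

\begin{lemma}\label{lem:faithful}
For every odd $M$ and every marked $v\in V_M$, the point $\varphi_v$ is faithful. Its coordinates are distinct non-zero algebraic integers.
\end{lemma}

\begin{proof}
Let $K=\Q(\sqrt{-1})$. A root of unity of odd order has the same degree over $K$ as over $\Q$. So it is $1$ if it lies in $K$, and it is a cube root of unity if it has at most two conjugates over $K$. We first show:
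\begin{itemize}
\item[$(*)$] If $\eta_1s_1+\eta_2s_2=\eta_3s_3$ with $s_j\in K^*$ and roots of unity $\eta_j$ of odd order, then $\eta_1=\eta_2=\eta_3$ or $s_1=s_2=-s_3$.
\end{itemize}
We may assume $\eta_1=1$. Every conjugate $\eta$ of $\eta_2$ over $K$ satisfies $|s_1+\eta s_2|=|s_3|$, and this equation has at most two solutions on the unit circle. So $\eta_2$, and then also $\eta_3\in K(\eta_2)$, is a cube root of unity. Up to a factor, the only $K$-linear relation between the three cube roots of unity is that their sum vanishes. This gives $(*)$.

The coordinates of $\varphi_v$ have the form $\theta s$ with $\theta\in J_M$ and $s\in\Omega$. Such a number is a non-zero algebraic integer, it determines $\theta$ and $s$, and it does not lie in $K$. Two such numbers do not add up to zero. By Lemma~\ref{lem:choice}(1), the coordinates are distinct. This settles (R0) and (R5), and shows that a relation involving $0$ holds at $\varphi_v$ only if it holds trivially. We consider the remaining relations between coordinates.

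In a relation (R1), the three roots of unity agree by $(*)$, since elements of $\Omega$ have positive real part. By Lemma~\ref{lem:choice}(2), the relation is prescribed.

A relation (R2) reads $\theta^2s^2=\eta s'$. It gives $\eta=\theta^2$ and $s^2=s'$. By Lemma~\ref{lem:choice}(3), it is one of the relations \eqref{eq:square}.

A relation (R3) reads $\theta s+\theta^2s^2=\eta s'$. As $\theta\neq\theta^2$ and $s\neq-s'$, it contradicts $(*)$.

A relation (R4) reads $\theta^{-1}s=(\zeta s'-s)^2$, where $\zeta$ is a root of unity of odd order. Every conjugate of $\zeta$ over $K$ satisfies $|\zeta s'-s|^2=|s|$, so again $\zeta^3=1$. If $\zeta=1$, then $\theta\in K$, which is false. Otherwise the angle between $\zeta s'$ and $s$ exceeds $2\pi/3-\pi/6=\pi/2$. Then $|\zeta s'-s|^2>|s|^2\geq|s|$, a contradiction.
\end{proof}

For a marked point $v$ we write $S_v=S_{\varphi_v}$ and define
\[
f_v=c_{S_v}+(2x+4y+z)^{d+1},\qquad\text{where } d=\deg c_{S_v}=6M|\Lambda|+6 .
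\]
We can now state the main result of the section.

\begin{theorem}\label{thm:encoding}
Let $M$ be odd, and let $v,w\in V_M$ be marked. Then $f_v$ and $f_w$ are superisolated, and the following holds.
\begin{enumerate}
\item If $v$ and $w$ lie on an irreducible subvariety of $V_M$, then $f_v$ and $f_w$ have the same type.
\item Suppose that $f_v$ and $f_w$ have the same type. If the coordinate with index $(i,\theta)$ is constant on the connected component of $v$ in $V_M$, then $w_i(\theta)=v_i(\theta)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The singular points of $V(c_{S_v})$ at infinity are $(1:0:0)$, $(0:1:0)$ and $(1:-1:0)$. The others are of the form $(x:y:1)$ with algebraic integers $x,y$. The form $2x+4y+z$ vanishes at none of them, so $f_v$ is superisolated.

(1) By Lemma~\ref{lem:W}, the preimage $Z\subset W_M$ of the subvariety is irreducible. Hence $Z\cap W^\circ_M$ is connected, and by Lemma~\ref{lem:faithful} it contains $\varphi_v$ and $\varphi_w$. All faithful points satisfy the same relations. By Proposition~\ref{prop:sets}(1), the forms $c_{S_\varphi}$ with $\varphi\in Z\cap W_M^\circ$ are a connected family of reduced forms with constant $\nu$. Now apply Proposition~\ref{prop:cone}.

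(2) By Proposition~\ref{prop:cone}, we have $c_{S_w}\in\Sigma(c_{S_v})$. Take $\psi_t\colon S_v\to\C$ as in Proposition~\ref{prop:sets}(3). Part (2) of that proposition gives $\psi_1(S_v)=S_w$. The equations of $\widetilde W_M$ are of the kinds (R1) and (R2), so $\psi_t\circ\varphi_v$ is a path in $\widetilde W_M$. By Lemma~\ref{lem:W}, it stays in $W_M$ and projects to a path in $V_M$ starting at $v$. Its coordinate with index $([p_i],\theta)$ is therefore constant, and $\theta\,(k_i+v_i(\theta))\in S_w$. As in the proof of Lemma~\ref{lem:faithful}, this implies
\[
k_i+v_i(\theta)=s_\lambda\big(w(\theta^-),w(\theta)\big)
\]
for some $\lambda$. Lemma~\ref{lem:choice}(4) gives the claim.
\end{proof}

\begin{remark}\label{rem:formula}
If $(a,a)$ is admissible, the constant map $v=a$ is a marked point of $V_M$ for every odd $M$. Let $\alpha=(\alpha_1,\ldots,\alpha_m)$ be the list of the values $s_\lambda(a,a)$. Taking the products over $J_M$, we see that $f_v$ is equal to
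\begin{equation}\label{eq:f}
f_{\alpha,M}=z(yz-x^2)\prod_{l\in\{x,\,y,\,x+y\}}\Big(l\prod_{j=1}^m\big(l^{2M}+l^M(\alpha_jz)^M+(\alpha_jz)^{2M}\big)\Big)+(2x+4y+z)^{6mM+7}.
\end{equation}
Here $M$ occurs only in the exponents.
\end{remark}

\section{Simulating a Turing Machine by $\mu$-Constant Deformations}\label{sec:machine}

Let $T$ be a deterministic Turing machine with one two-sided infinite tape, blank symbol $0$, initial state $q_0$ and halting state $q_h$. For a state $q\neq q_h$ and a tape letter $a$, the transition $\delta(q,a)=(q',a',D)$ specifies the new state, the letter to be written, and a direction $D\in\{\leftarrow,\rightarrow\}$. The machine is started on the blank tape. We first replace $T$ by reversible rules which change one letter at a time, and then translate these into a cyclic system.

The alphabet $\mathcal A$ consists of the tape letters $a$, the \emph{head letters} $(q,a)$, the \emph{arrival letters} $(q,a,D)$, and two further symbols $\square$ and $*$. A \emph{word} is a map $J_M\to\mathcal A$. The left and right neighbours of the position $\theta$ are $\theta^-$ and $\theta^2$. A \emph{move} changes a single letter according to one of the following rules, applied in either direction.
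\begin{itemize}
\item[(M1)] $\square\leftrightarrow(q_0,0)$, if both neighbours are $\square$.
\item[(M2)] $\square\leftrightarrow0$, if exactly one of the two neighbours is $\square$.
\item[(M3)] For each transition $\delta(q,a)=(q',a',\rightarrow)$ and each tape letter $b$:
\begin{itemize}
\item[] $b\leftrightarrow(q',b,\rightarrow)$, if the left neighbour is $(q,a)$;
\item[] $(q,a)\leftrightarrow a'$, if the right neighbour is $(q',b,\rightarrow)$.
\end{itemize}
For transitions to the left, we take the mirror images of these rules.
\item[(M4)] $(q,b,D)\leftrightarrow(q,b)$, if each neighbour is a tape letter or $\square$.
\item[(M5)] $(q_h,a)\leftrightarrow *$ without condition, and $X\leftrightarrow*$ for any $X\in\mathcal A$, if a neighbour is $*$.
\end{itemize}
Two words are \emph{equivalent} if they are related by a sequence of moves.

\begin{lemma}\label{lem:words}
If $T$ does not halt, then for every odd $M$, no word equivalent to the constant word $\square$ contains $*$. If $T$ halts after visiting $s$ cells, and $M$ is a power of $3$ with $2M\geq s+2$, then the constant words $\square$ and $*$ are equivalent.
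\end{lemma}

\begin{proof}
In the second case, $J_M$ is one cycle of length $2M$. Create a head by (M1) and the other $s-1$ cells by (M2). Each step of $T$ is carried out by the two rules in (M3), followed by (M4). When the state $q_h$ is reached, (M5) turns all letters into $*$.

Now suppose that $T$ does not halt. Call a word \emph{good} if it does not contain $*$, every cycle of $J_M$ contains a $\square$, and every maximal block of letters different from $\square$ has the following two properties.

First, apart from tape letters, the block contains exactly one of the following:
\begin{itemize}
\item[(i)] a head letter;
\item[(ii)] two adjacent letters $(q,a)(q',b,\rightarrow)$ with $\delta(q,a)=(q',a',\rightarrow)$ for some $a'$, or the mirror image of this pattern;
\item[(iii)] an arrival letter.
\end{itemize}
Padded with blanks, such a block describes a configuration of $T$. Here we read the arrival letter $(q',b,D)$ as the tape letter $b$ in case (ii), and as the head letter $(q',b)$ in case (iii). The second property is that $T$ runs forever from this configuration.

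The constant word $\square$ is good, and we check that moves preserve goodness. Rule (M5) does not apply to a good word. Rule (M1) creates or deletes a block describing the initial configuration. Rule (M2) adds or removes a blank at one end of a block. Both require a neighbouring $\square$, which they keep, and neither joins or splits blocks. The first rule in (M3) passes between (i) and (ii), and (M4) passes between (i) and (iii). Neither changes the configuration. The second rule in (M3) passes between (ii) and (iii), and changes the configuration by one step of $T$, forwards or backwards. Since $T$ is deterministic, it runs forever from a configuration if and only if it does so from the next one. Hence all words equivalent to $\square$ are good.
\end{proof}

A \emph{box} is a subset $B=B_1\times B_2\times B_3$ of $\mathcal A^3$ of one of the following two forms. For $X\in\mathcal A$ there is the \emph{idle box} $\mathcal A\times\{X\}\times\mathcal A$. Whenever a rule allows $X\leftrightarrow X'$ between the neighbours $Y$ and $Y'$, there is the box $\{Y\}\times\{X,X'\}\times\{Y'\}$. A \emph{boxed word} is a word $X$ together with boxes $B(\theta)$ such that
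\[
\big(X(\theta^-),X(\theta),X(\theta^2)\big)\in B(\theta)\qquad\text{for all }\theta\in J_M .
\]
If two boxed words have the same boxes and differ in one letter, then the words are related by a move. Conversely, start with a word and its idle boxes. Any move can be performed by changing the box at the position in question, then the letter, and then the box back to an idle one.

Fix $\Delta\in\{1,-1\}$. We define a cyclic system with variables $w_X,w^-_X$ for $X\in\mathcal A$, variables $e_B,e_B^-$ for all boxes $B$, and two variables $\tau,\sigma$. Consecutive positions are linked by
\[
w_X(\theta)=w^-_X(\theta^2),\qquad e_B(\theta)=e^-_B(\theta^2).
\]
At each position we impose
\begin{gather}
\textstyle\sum_Xw_X=1,\qquad\sum_Be_B=1,\label{eq:sum}\\
e_Bw^-_X=0\ \ (X\notin B_1),\qquad e_Bw_X=0\ \ (X\notin B_2),\qquad e^-_Bw_X=0\ \ (X\notin B_3),\label{eq:box}\\
\tau^2-\Delta=\sigma,\qquad\sigma\,(1-w_*)=0.\label{eq:tau}
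\end{gather}
By \eqref{eq:tau}, the coordinate $\tau$ can leave the two values $\pm\sqrt\Delta$ only where the letter $*$ is present. Let $P$ be the set of vectors in which $w,w^-,e,e^-$ are standard basis vectors, $\tau=\pm\sqrt\Delta$, and $\sigma=0$. The size of this system is polynomial in the size of $T$.

A boxed word defines two marked points of $V_M$, one with $\tau=\sqrt\Delta$ everywhere and one with $\tau=-\sqrt\Delta$ everywhere. Let $v^+$ and $v^-$ be those defined by the constant word $\square$ with its idle boxes. They are constant maps. So by Remark~\ref{rem:formula}, we have $f_{v^\pm}=f_{\alpha^\pm,M}$ with vectors $\alpha^\pm$ which do not depend on $M$.

\begin{theorem}\label{thm:machine}
Let $\Delta\in\{1,-1\}$. From a Turing machine $T$ one can compute in polynomial time two vectors $\alpha^+,\alpha^-\in\Z[\sqrt\Delta]^m$, complex conjugate to each other if $\Delta=-1$, such that the germs $f_M^\pm=f_{\alpha^\pm,M}$ in \eqref{eq:f} are superisolated for all odd $M$, and the following holds.
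\begin{enumerate}
\item If $T$ does not halt, then $f^+_M$ and $f_M^-$ have different types for every odd $M$.
\item If $T$ halts after visiting $s$ cells, and $M$ is a power of $3$ with $2M\geq s+2$, then $f^+_M$ and $f_M^-$ have the same type.
\end{enumerate}
\end{theorem}

\begin{proof}
The vectors are computed by Algorithm~\ref{alg:labels}. The values $s_\lambda$ are polynomials with integer coefficients, so $\alpha^\pm\in\Z[\sqrt\Delta]^m$, and the two vectors are conjugate if $\Delta=-1$. The germs are superisolated by Theorem~\ref{thm:encoding}.

(1) Consider a point of $V_M$. For each $\theta$, choose a letter $X(\theta)$ and a box $B(\theta)$ whose coordinates at $\theta$ do not vanish. This is possible by \eqref{eq:sum}, and by \eqref{eq:box} every such choice is a boxed word. Keeping the boxes and changing the letters one at a time, we see that all words obtained in this way are equivalent. So the point determines an equivalence class of words. A choice remains possible at all nearby points, hence this class is locally constant on $V_M$.

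By Lemma~\ref{lem:words}, the coordinates $w_*(\theta)$ therefore vanish on the connected component of $v^+$. By \eqref{eq:tau}, we have $\tau(\theta)^2=\Delta$ on this component, so $\tau(\theta)$ is constant on it. It takes a different value at $v^-$. Now apply Theorem~\ref{thm:encoding}(2).

(2) Suppose that two boxed words differ in one letter or in one box. Then the line through their marked points with the same sign of $\tau$ lies in $V_M$. Indeed, the equations are affine linear in $(w,w^-)$ when the other variables are fixed, and likewise in $(e,e^-)$. By Lemma~\ref{lem:words}, each of $v^+$ and $v^-$ is joined by a chain of such lines to the marked point of the same sign for the constant word $*$ with its idle boxes. These last two points lie on the irreducible curve in $V_M$ given by $\tau(\theta)=t$ and $\sigma(\theta)=t^2-\Delta$, $t\in\C$, with all other coordinates fixed. Apply Theorem~\ref{thm:encoding}(1) to each link of the resulting chain.
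\end{proof}

\section{The Complexity of Determining the Type}\label{sec:complexity}

To obtain short inputs, we replace the germs \eqref{eq:f} by stably equivalent germs of low degree, compare \cite{Stevens}. A \emph{program} for $f\in\C[x,y,z]$ is a sequence of polynomials $g_j(x,y,z,w_1,\ldots,w_{j-1})$ without constant term, $j=1,\ldots,k$, together with a quadratic form $q(x,y,z,w)$ which becomes $f$ under the successive substitutions $w_j=g_j$.

\begin{lemma}\label{lem:program}
Given a program for a germ $f\in\m^3$ with finite Milnor number, the polynomial
\[
F=q+\sum_{j=1}^ku_j\,(g_j-w_j)\in\C[x,y,z,w,u]
\]
has corank three and residual part $f$.
\end{lemma}

\begin{proof}
The functions $x,y,z$ and $\tilde w_j=g_j-w_j$ are coordinates. In these coordinates $q=f+\sum\tilde w_jh_j$, where the $h_j$ do not depend on $u$, and vanish at the origin because $q\in\m^2$. With $\tilde u_j=u_j+h_j$ we get $F=f+\sum\tilde u_j\tilde w_j$.
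\end{proof}

\begin{theorem}\label{thm:complexity}\
\begin{enumerate}
\item For every fixed $n\geq3$, the type problem in $n$ variables is {\rm PSPACE}-complete.
\item The type problem in arbitrarily many variables is {\rm EXPSPACE}-complete. It remains so for polynomials of degree three and corank three.
\end{enumerate}
Both statements remain true if the input is restricted to rational coefficients. They also remain true if it is restricted to pairs $(f,\bar f)$ of complex conjugate polynomials.
\end{theorem}

\begin{proof}
We begin with the upper bounds. By B\'ezout's theorem, a finite Milnor number of a polynomial of degree $D$ is at most $D^n$. It can therefore be computed by linear algebra in $\OO_n/\m^{D^n+1}$, and we may assume that both germs have the same Milnor number $\mu$.

For a germ $g$, the numbers $\dim\OO_n/(\Jac(g)+\m^j)$ increase strictly with $j$ until they reach $\mu(g)$, by Nakayama's lemma. So $\mu(g)=\mu$ if and only if $\dim\OO_n/(\Jac(g)+\m^{\mu+1})=\mu$. This says that a certain matrix $A(g)$, whose entries are linear in the $(\mu+1)$-jet of $g$, has a given rank $\rho$. Introduce an unknown matrix $B$, and impose the conditions
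\[
ABA=A,\qquad BAB=B,\qquad AB\text{ and }BA\text{ are Hermitian},\qquad\operatorname{tr}(AB)=\rho .
\]
They express that $B$ is the Moore--Penrose inverse of $A=A(g)$ and that $A$ has rank $\rho$. This inverse is unique, and it is continuous on matrices of fixed rank. We obtain a real algebraic set, defined by equations of degree $\leq3$, which is homeomorphic to the set of jets with Milnor number $\mu$. The two given germs yield rational points of it, which are computed by linear algebra. The resulting instance of Theorem~\ref{thm:canny} has polynomial size if $n$ is fixed. In general it has size $2^{s^{O(1)}}$ for an input of length $s$. This proves both upper bounds.

For the lower bounds, fix a language in PSPACE or EXPSPACE and a machine deciding it within the corresponding space bound. For an input $\omega$, let $T_\omega$ be the machine which writes $\omega$ on the blank tape, runs the given machine, halts if it accepts, and runs forever if it rejects. Let $M$ be the least power of $3$ such that $2M-2$ is at least the space bound for $T_\omega$. By Theorem~\ref{thm:machine}, the germs $f_M^\pm$ for $T_\omega$ have the same type if and only if $\omega$ lies in the language.

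In the case of PSPACE, $M$ is polynomially bounded, and \eqref{eq:f} can be expanded in polynomial time. For $n>3$ we add squares of new variables and use Lemma~\ref{lem:stable}.

In the case of EXPSPACE, $\log M$ is polynomially bounded. Computing the $M$-th powers by repeated cubing, we obtain in polynomial time programs for $f^\pm_M$ in which every $g_j$ is a linear form or a product of two variables. The polynomials given by Lemma~\ref{lem:program} are then cubic and have corank three. By Lemma~\ref{lem:stable}, they have the same type if and only if $f_M^+$ and $f_M^-$ do.

In both cases, $\Delta=1$ gives integer coefficients, and $\Delta=-1$ gives conjugate pairs.
\end{proof}

By a \emph{classifier} for a class of polynomials we mean an algorithm which assigns a finite string to each of them, such that two polynomials in the same variables receive the same string exactly when they have the same type. The string may be a name, a list of invariants, or a normal form chosen once for each type.

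\begin{corollary}\label{cor:classifier}
There is an $\varepsilon>0$ such that no classifier for cubic polynomials of corank three runs in time $O(2^{s^\varepsilon})$ on inputs of length $s$. If there is a classifier for polynomials in three variables which runs in polynomial time, then ${\rm P}={\rm PSPACE}$.
\end{corollary}

\begin{proof}
A classifier solves the type problem by comparing two strings, which gives the second claim. By the space hierarchy theorem, some language in EXPSPACE cannot be decided in space $O(2^s)$. Its reduction to the type problem produces inputs of length at most $s^k$, for some $k$ and all large $s$. Any $\varepsilon<1/k$ has the required property.
\end{proof}

\begin{remark}
For fixed $n$, finite determinacy reduces right-equivalence of two germs to the solvability of a polynomial system of polynomial size. Under the generalized Riemann hypothesis, this lies in the polynomial hierarchy \cite{Koiran}. Assuming this hypothesis, and that the hierarchy differs from PSPACE, the type problem is thus strictly harder than deciding the finer relation of right-equivalence.
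\end{remark}

We turn to series. It suffices to consider series of the very simple form
\begin{equation}\label{eq:series}
G(x_1,\ldots,x_n)+\sum_{j=1}^{r}x_j\,x_{r+j}^{2k+1},\qquad k=0,1,2,\ldots,
\end{equation}
where $G$ is a fixed cubic polynomial with integer coefficients and $2r\leq n$.

\begin{theorem}\label{thm:series}
There is no algorithm which decides, for two series \eqref{eq:series} all of whose members are isolated singularities of corank three, whether some member of the first has the same type as some member of the second.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:machine} to a machine $T$, with $\Delta=1$ and $M=2k+1$. Consider the following program for $f_M^\pm$. Its first steps compute the linear forms $x$, $y$, $x+y$, $2x+4y+z$ and $\alpha^\pm_jz$. The next steps raise each of these new variables to the power $M$, in one step each. By \eqref{eq:f}, the remaining steps can be taken to be linear forms and products of two variables, independent of $M$. After renaming the variables, Lemma~\ref{lem:program} gives two series of the form \eqref{eq:series} with residual parts $f_M^+$ and $f^-_M$.

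These residual parts have multiplicity $6mM+6$. By Lemma~\ref{lem:stable} and Theorem~\ref{thm:FP}, members with different values of $k$ have different types. By Lemma~\ref{lem:stable} and Theorem~\ref{thm:machine}, the two series therefore have a type in common if and only if $T$ halts. This is undecidable.
\end{proof}

In particular, no algorithm can check whether a finite list of series of corank three is free of repetitions.

\section{Computing the Modality}\label{sec:modality}

For the germs treated in \cite{BMP2}, the modality is found by counting lattice points. In general, Gabrielov's theorem \cite{Gab}, see also \cite[\S15]{AGV}, says that the modality of $f$ equals $\mu(f)-1-\gamma$. Here $\gamma$ is the codimension at $f$ of the $\mu$-constant stratum in the space of jets in $\m^2$.

\begin{theorem}\label{thm:modality}
It is {\rm NP}-hard to compute the modality of a polynomial in $\Z[x,y,z]$ with an isolated singularity at the origin.
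\end{theorem}

\begin{proof}
Consider a graph with vertices $1,\ldots,N$, and let $a$ be the maximal size of an independent set. Computing $a$ is NP-hard. Take the cyclic system with the equations $v_iv_j=0$ for all edges $\{i,j\}$, and with $P=\{0\}$. Let $M=1$, and let $f$ be the germ of the marked point $v=0$. It can be computed in polynomial time. Let $c$ be its initial form, of degree $d$.

Since $|J_1|=2$, the variety $V_1$ is a union of linear subspaces, and the largest of them has dimension $2a$. By Lemma~\ref{lem:W}, the preimage $Z\subset W_1$ of such a largest subspace is irreducible, contains $\varphi_v$, and satisfies $\dim Z=\dim W_1=2a+2|F|$.

As in the proof of Theorem~\ref{thm:encoding}(2), every form in $\Sigma(c)$ can be written as $c_{S_\varphi}\circ g$ with $\varphi\in W_1$ and $g\in\operatorname{GL}_3(\C)$. Conversely, this formula maps the irreducible variety $(Z\cap W_1^\circ)\times\operatorname{GL}_3(\C)$ into $\Sigma(c)$. The image contains $c$, and the fibres are finite by Proposition~\ref{prop:sets}(2). Hence $\Sigma(c)$ has dimension $9+2a+2|F|$ at $c$.

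By Proposition~\ref{prop:cone}, the $\mu$-constant stratum coincides near $f$ with the product of $\Sigma(c)$ and the space of terms of degree $>d$. So $\gamma=\binom{d+3}{3}-4-(9+2a+2|F|)$, and the modality of $f$ is
\[
\mu(f)+12-\binom{d+3}{3}+2|F|+2a .
\]
The numbers $\mu(f)$, $d$ and $|F|$ can be computed in polynomial time, so the modality determines $a$ in polynomial time.
\end{proof}

\end{document}
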